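# $L^p$ regularity of the Bergman projection fails on domains of finite type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a bounded pseudoconvex domain in $\mathbb C^3$ with smooth real-algebraic boundary whose Bergman and Szegő projections are bounded on $L^p$ only for $p=2$. In such examples the Bergman projection also loses derivatives in Hölder and $L^p$-Sobolev spaces. We determine the exact $L^p$ range of the Bergman projection for every bounded domain $\{\sum c_\alpha|z^\alpha|^2<1\}$ with $c_\alpha>0$. We also construct a smoothly bounded pseudoconvex domain in $\mathbb C^2$ whose range is $\{2\}$.

## 1. Introduction

Let $P$ be the Bergman projection of a bounded domain $\Omega\subset\mathbb C^n$, and let $K$ be its kernel. Write $\mathcal I(\Omega)$ for the set of $p\in(1,\infty)$ for which $P$ is bounded on $L^p(\Omega)$. Problems 3 and 2 of Zeytuncu's survey [24] ask:

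- Is $\mathcal I(\Omega)=(1,\infty)$ for every bounded pseudoconvex domain of finite type in $\mathbb C^n$, $n\ge3$?
- Does $\mathcal I(\Omega)$ contain a neighborhood of $2$ for every smoothly bounded pseudoconvex domain?

We answer both questions negatively.

### Previously known results

The equality $\mathcal I(\Omega)=(1,\infty)$ holds for strongly pseudoconvex domains (Phong–Stein [22], Lanzani–Stein [16]). It holds for pseudoconvex domains of finite type in $\mathbb C^2$ (Nagel–Rosay–Stein–Wainger [21], McNeal [17]). In higher dimensions it holds for finite type domains that are decoupled [17], are convex (McNeal–Stein [18]), or have locally diagonalizable Levi form (Charpentier–Dupain [6]).

Barrett and Şahutoğlu [2] proved unboundedness on smooth bounded worm domains, for $p$ outside an interval around $2$. Those domains have infinite type. The known examples with $\mathcal I(\Omega)=\{2\}$ are not pseudoconvex (Barrett [1]), not smooth (Zeytuncu [23], Edholm–McNeal [10]), or not bounded [15]. A nonsmooth example for the Szegő projection is in [19]. See [5] for a 2026 account of the subject.

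Du [9] recently disproved sup-norm estimates for $\bar\partial$ on domains of finite type. That paper uses a different obstruction and does not treat these projections. I know of no earlier answer to either question above.

### New results

**Theorem A.** *On the domain*
$$\Omega=\{(z_0,z_1,w)\in\mathbb C^3:\ |w|^2+|z_0|^8+|z_0|^4|z_1|^2+|z_1|^8<1\},$$
*the Bergman projection is bounded on $L^p$, $1<p<\infty$, only for $p=2$. The same holds for the Szegő projection with respect to surface measure.*

The failure is by a power. For integers $d\ge1$ and $a\ge2$, put
$$\Phi(z)=|z_0|^{2a^2}+\sum_{l=1}^d\big(|z_0^az_l|^2+|z_l|^{2a^2}\big),\qquad \Omega_{d,a}=\{|w|^2+\Phi(z)<1\}\subset\mathbb C^{d+2},$$
$$\sigma=(ad-1)(a^{-1}-a^{-2}-a^{-3})>0,\qquad \beta=d+1-(ad-1)a^{-2}.$$
The domain of Theorem A is $\Omega_{1,2}$, for which $\sigma=1/8$.

**Theorem B.** *Let $s,t\ge0$. None of the following estimates holds for all $f\in C_c^\infty(\Omega_{d,a})$:*

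1. *$\|Pf\|_{W^{t,p}}\le C\|f\|_{W^{s,p}}$, if $1<p<\infty$ and $t>s-\sigma|\frac1p-\frac12|$;*
2. *$\|Pf\|_{C^t}\le C\|f\|_{C^s}$, if $t>s-\sigma/2$;*
3. *$\|Pf\|_q\le C\|f\|_\infty$, if $q>2\beta/\sigma$.*

Here $C^s$ is the Hölder scale on the closure, and fractional Sobolev spaces are defined by complex interpolation. Thus $P$ is bounded on no $C^s$, and on no $W^{s,p}$ with $p\neq2$. In dimension $n=d+2$, we have $\sigma\to n-2$ and $2\beta/\sigma\to2+\frac2{n-2}$ as $a\to\infty$.

Next we classify a whole family of domains. Let $A\subset\mathbb Z_{\ge0}^n\setminus\{0\}$ be a finite set containing the exponent of a pure power of each variable. For $c_\alpha>0$ put
$$\Omega_A=\Big\{z\in\mathbb C^n:\sum_{\alpha\in A}c_\alpha|z^\alpha|^2<1\Big\}.$$
The defining function is plurisubharmonic and has positive radial derivative on the boundary. So $\Omega_A$ is bounded and pseudoconvex with smooth real-analytic boundary, and hence of finite type [7, 8]. The domains $\Omega_{d,a}$ belong to this family.

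Write $\mathbf 1=(1,\dots,1)$.

- A *cut* is a set $J=\{\alpha\in A:\langle\alpha,v\rangle\le1\}$, where $v\in[0,\infty)^n$ has at least one zero coordinate.
- A subset of $A$ is *full* if it lies in no coordinate hyperplane.
- $A$ is *balanced* if $\mathbf 1\in\operatorname{span}J$ for every full cut $J$.

**Theorem C.** *Let $n\ge2$.*

1. *If $A$ is balanced, then $\mathcal I(\Omega_A)=(1,\infty)$. Even the operator with kernel $|K|$ is bounded on these $L^p$ spaces.*
2. *If $A$ is not balanced, then $\mathcal I(\Omega_A)=\{2\}$, and the Szegő projection is also bounded only for $p=2$.*

For example, $\{|w|^2+|z_0|^6+|z_0z_1|^2+|z_1|^6<1\}$, the bounded analogue of Herbort's domain [12], is balanced. The domain of Theorem A is not, as $v=(\frac13,\frac13,0)$ shows.

By [17, 21], dimension three is the least possible for a finite type counterexample. Without finite type, dimension two suffices.

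**Theorem D.** *There is a bounded pseudoconvex complete Reinhardt domain in $\mathbb C^2$ with $C^\infty$ boundary, strongly pseudoconvex off one circle, whose Bergman and Szegő projections are bounded on $L^p$, $1<p<\infty$, only for $p=2$.*

### Method and credit

We start from the idea used by Chakrabarti, Cinzori, Gaidhane, Gregory and Wright [4], following [3], to compute Bergman kernels of monomial polyhedra. A monomial change of variables relates such a polyhedron to a product domain, at the cost of a monomial Jacobian. Characters then reduce the kernel to a sum over lattice points.

We apply this idea to the slices of a smooth domain at depth $1/k$, which are approximately cut out by monomial inequalities. In Theorem A, a monomial map turns part of the slice into a long annulus times a disc. One character spreads its $L^2$ mass evenly along the annulus. The Jacobian, however, makes the Euclidean volumes of the two ends differ by a power of $k$.

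Testing $P$ on one monomial is standard [10, 23]. Newton polyhedra and monomial maps were used for diagonal kernel estimates in [14, 20]. Section 5 uses Hörmander's slowly varying metrics [13, §1.4] and a Schur test in the manner of Forelli–Rudin [11].

## 2. Testing on monomials

Let $\Omega$ be a bounded pseudoconvex complete Reinhardt domain. Put $x_l=\log|z_l|^2$, and let $D\subset\mathbb R^n$ be the corresponding convex image of $\Omega$. Then $dV=\pi^ne^{\langle\mathbf 1,x\rangle}dx\,d\theta$, where $d\theta$ is normalized Haar measure on the torus. For $\xi\in(0,\infty)^n$ set
$$N(\xi)=\int_De^{\langle\xi,x\rangle}dx,\qquad h(\xi)=\sup_{x\in D}\langle\xi,x\rangle,\qquad g_\xi(x)=h(\xi)-\langle\xi,x\rangle .$$

Let $\Lambda=\{1,2,\dots\}^n$. The monomials $e_m=z^{m-\mathbf 1}$, $m\in\Lambda$, form an orthogonal basis of the Bergman space, and
$$\|e_m\|_p^p=\pi^nN\big(\mathbf 1+\tfrac p2(m-\mathbf 1)\big).$$
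If $f\in L^2$ is $e_m$ times a torus-invariant function, orthogonality of characters gives
$$Pf=\langle f,e_m\rangle\, e_m/\|e_m\|_2^2.\tag{1}$$
With $p'$ the conjugate exponent, define
$$M_p(m)=\|e_m\|_p\|e_m\|_{p'}/\|e_m\|_2^2 .$$

**Lemma 1.** *If $\sup_mM_p(m)=\infty$, then $p\notin\mathcal I(\Omega)$. If in addition $\partial\Omega$ is smooth and transverse to the radial vector field, the Szegő projection is unbounded on $L^p(\partial\Omega)$.*

*Proof.* For the bounded function $f=e_m|e_m|^{p'-2}$, formula (1) gives $\|Pf\|_p/\|f\|_p=M_p(m)$.

The same computation applies to the Szegő projection, with boundary norms. The vector field $|z^\gamma|^p z$ has real divergence $(2n+p|\gamma|)|z^\gamma|^p$. The divergence theorem and transversality give
$$\int_{\partial\Omega}|z^\gamma|^p\asymp(1+|\gamma|)\int_\Omega|z^\gamma|^p$$
uniformly in $\gamma$. Since $\frac1p+\frac1{p'}=1$, the boundary version of $M_p(m)$ is comparable to $M_p(m)$. ∎

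## 3. Proofs of Theorems A and B

Work on $\Omega_{d,a}$. Let $k$ be a large integer and put $e=z_0^{ad-1}w^k$. Constants in this section do not depend on $k$.

**The $L^2$ norm.** Integrating in $w$ gives
$$\|e\|_2^2=\frac{\pi}{k+1}\int_{\Phi<1}|z_0|^{2ad-2}(1-\Phi)^{k+1}dV
\le\frac\pi k\int_{\mathbb D^{d+1}}|z_0|^{2ad-2}\exp\Big(-k\sum_{l=1}^d|z_0^az_l|^2\Big)dV.$$
The monomial map $\zeta_0=z_0$, $\zeta_l=z_0^az_l$ has Jacobian $z_0^{ad}$. It carries $|z_0|^{2ad-2}dV(z)$ to $|\zeta_0|^{-2}dV(\zeta)$, and the condition $|z_l|<1$ to $|\zeta_l|<|\zeta_0|^a$. With $r=|\zeta_0|^2$ we obtain
$$\|e\|_2^2\lesssim\frac1k\int_0^1\min(r^a,k^{-1})^d\,\frac{dr}r\lesssim k^{-d-1}\log k.\tag{2}$$

**The two ends.** Put $\tau_0=a^{-2}$, $\tau_1=a^{-1}-a^{-3}$ and $L=2d+2$. For $i=0,1$, let $B_i$ be the set where
$$\tfrac12k^{-\tau_i}<|z_0|^2<k^{-\tau_i},\qquad |z_l|^2<k^{a\tau_i-1}\quad(1\le l\le d),\qquad \tfrac Lk<1-|w|^2<\tfrac{2L}k.$$
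We have $a^2\tau_i\ge1$ and $a^2(1-a\tau_i)\ge1$. So each of the $2d+1$ terms of $\Phi$ is at most $1/k$ on $B_i$, and $B_i\subset\Omega_{d,a}$. Moreover
$$|B_i|\asymp k^{-d-1+(ad-1)\tau_i},\qquad |e|^2\asymp k^{-(ad-1)\tau_i}\asymp k^{-d-1}|B_i|^{-1}\ \text{ on }B_i.\tag{3}$$
In particular, $|B_0|\asymp k^{-\beta}$ and $|B_1|/|B_0|\asymp k^\sigma$.

Estimate $\|e\|_p$ from below on one box and $\|e\|_{p'}$ on the other. With the appropriate choice of boxes, (2) and (3) give
$$\frac{\|e\|_p\|e\|_{p'}}{\|e\|_2^2}\gtrsim\frac{k^{\sigma|1/p-1/2|}}{\log k}.$$
This is unbounded for $p\ne2$. Lemma 1 proves Theorem A. ∎

**Smooth test functions.** Choose a torus-invariant cutoff $\chi_i\in C_c^\infty(B_i)$ with $0\le\chi_i\le1$ and $\int\chi_i\asymp|B_i|$. All side lengths of $B_i$ are $\gtrsim1/k$. Taking a product of rescaled bump functions, we may therefore assume that the derivatives of $\chi_i$ of order $j$ are $O(k^j)$. The same bounds hold for $f_i=\chi_i\,e/|e|$. By interpolation,
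$$\|f_i\|_{C^s}\lesssim k^s,\qquad\|f_i\|_{W^{s,p}}\lesssim k^s|B_i|^{1/p}.$$
By (1)–(3), $Pf_i$ is a multiple of $e$, and
$$|Pf_i|\gtrsim\frac{(|B_i|/|B_{1-i}|)^{1/2}}{\log k}\quad\text{on }B_{1-i}.\tag{4}$$

On each circle $\theta\mapsto(z,e^{i\theta}w)$, the function $Pf_i$ has the single frequency $k$. Hence $\|Pf_i\|_{C^t}\gtrsim k^t\|Pf_i\|_\infty$.

The projection onto this frequency maps $W^{t,p}$ to $L^p$ with norm $O(k^{-t})$. This follows by integration by parts in $\theta$ for integer $t$, and by interpolation in general. Hence $\|Pf_i\|_{W^{t,p}}\gtrsim k^t\|Pf_i\|_p$.

Take $i=1$ if $p\ge2$ and $i=0$ if $p<2$. Then (4) yields
$$\frac{\|Pf_i\|_{W^{t,p}}}{\|f_i\|_{W^{s,p}}}\gtrsim\frac{k^{t-s+\sigma|1/p-1/2|}}{\log k},\qquad
\frac{\|Pf_1\|_{C^t}}{\|f_1\|_{C^s}}\gtrsim\frac{k^{t-s+\sigma/2}}{\log k},\qquad
\frac{\|Pf_1\|_q}{\|f_1\|_\infty}\gtrsim\frac{k^{\sigma/2-\beta/q}}{\log k}.$$
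Letting $k\to\infty$ proves Theorem B. ∎

## 4. Proofs of Theorem D and Theorem C(2)

The next lemma isolates the obstruction. We use the notation of Section 2.

**Lemma 2.** *For $m\in\Lambda$ and $x^+,x^-\in\overline D$,*
$$M_p(m)\ge2^{-n}\exp\Big(\tfrac12\big|\tfrac1p-\tfrac12\big|\,|\langle\mathbf 1,x^+-x^-\rangle|-\tfrac14g_m(x^+)-\tfrac14g_m(x^-)\Big).$$

*Proof.* Put $\gamma=\frac1p-\frac12$, $\xi=\mathbf 1+\frac p2(m-\mathbf 1)$ and $\xi'=\mathbf 1+\frac{p'}2(m-\mathbf 1)$. Then $\xi/p=\frac m2+\gamma\mathbf 1$ and $\xi'/p'=\frac m2-\gamma\mathbf 1$. By convexity, $\frac12(D+x^\pm)\subset D$. Hence
$$N(\xi)\ge2^{-n}e^{\langle\xi,x^+\rangle/2}N(\xi/2),\qquad N(\xi')\ge2^{-n}e^{\langle\xi',x^-\rangle/2}N(\xi'/2).$$
Hölder's inequality gives
$$N(\xi/2)^{1/p}N(\xi'/2)^{1/p'}\ge N(m/2)\ge e^{-h(m)/2}N(m).$$
Insert these bounds in $M_p(m)=N(\xi)^{1/p}N(\xi')^{1/p'}/N(m)$, interchanging $x^+$ and $x^-$ if necessary. ∎

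### Proof of Theorem D

Let $\varphi(x)=xe^{-1/x}$ for $x>0$, and $\varphi(x)=0$ for $x\le0$. This function is smooth, and it is strictly increasing and strictly convex for $x>0$. Its derivatives of positive order are bounded, and $x-1\le\varphi(x)\le\max(x,0)$. Set
$$\Psi(x)=\sum_{j\ge1}2^{-j^3}\varphi(x+j^2),\qquad\Omega=\{(z,w):|w|^2+\Psi(\log|z|^2)<1\},$$
with $\Psi(-\infty)=0$.

The $j$-th term of $\Psi(\log|z|^2)$ vanishes for $|z|\le e^{-j^2/2}$. On bounded sets its derivatives of order $l$ are $O(2^{-j^3}j^2e^{lj^2/2})$. The sum is therefore smooth on $\mathbb C$. It tends to infinity with $|z|$. For $z\ne0$ it is strictly subharmonic and has positive radial derivative. So $\Omega$ has the stated geometric properties, the exceptional circle being $\{z=0,|w|=1\}$. Its boundary is transverse to the radial field.

For large $j$, put $k=2^{j^3}$ and $m=(1,k)$. On $D$ we have $x_2<\log(1-\Psi(x_1))\le-\Psi(x_1)$ and $k\Psi(x_1)\ge x_1+j^2-1$. Hence $h(m)\le1-j^2$.

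Suppose $-j^2\le x_1\le-(j-1)^2$. The terms of $\Psi(x_1)$ with index less than $j$ vanish, so
$$k\Psi(x_1)\le x_1+j^2+\sum_{i>j}i^22^{j^3-i^3}\le x_1+j^2+1\le2j.$$
At the boundary point above $x_1$ we have $0\ge x_2=\log(1-\Psi)\ge-\Psi-\Psi^2\ge-1$. Therefore $\langle m,x\rangle\ge-j^2-1-4j^2/k$, and $g_m(x)\le3$.

The boundary points $x^\pm$ above the two endpoints of the interval satisfy $\langle\mathbf 1,x^+-x^-\rangle\ge2j-2$. By Lemma 2, $M_p(m)\to\infty$ as $j\to\infty$ for every $p\ne2$. Apply Lemma 1. ∎

### Notation for $\Omega_A$

Dilating the coordinates changes neither $M_p$ nor the $L^p$ norms of the operators with kernels $K$ and $|K|$. So we may assume that a pure power of each variable has coefficient $1$. Put
$$F_\alpha(x)=c_\alpha e^{\langle\alpha,x\rangle},\qquad\delta=1-\sum_{\alpha\in A} F_\alpha .$$
Then $D=\{\delta>0\}\subset(-\infty,0)^n$.

Let $E(s)=e^s-1-s\ge0$. For $\mu>0$ and $b>-\mu$,
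$$\sup_s\big(bs-\mu E(s)\big)=(\mu+b)\log(1+b/\mu)-b\le b^2/\mu.\tag{5}$$

### Proof of Theorem C(2)

Let $J$ be a full cut with $\mathbf 1\notin\operatorname{span}J$, defined by $v$. Multiplying $v$ by a number slightly less than $1$, we arrange that $\langle\alpha,v\rangle<1$ on $J$ and $\langle\alpha,v\rangle>1$ on $A\setminus J$. Choose $u\perp J$ with $\langle\mathbf 1,u\rangle=1$.

For large $k$, choose $\tau$ so that $y=-(\log k)v-\tau\mathbf 1$ lies on $\partial D$. Since $v\ge0$ has a zero coordinate, $0\le\tau\le\log\sum c_\alpha$. The numbers $\mu_\alpha=kF_\alpha(y)$ sum to $k$ and satisfy $\mu_\alpha\asymp k^{1-\langle\alpha,v\rangle}$. So for a fixed small $\varepsilon>0$ and all large $k$,
$$\sum_{\alpha\in J}\mu_\alpha^{-1}\le1,\qquad\sum_{\alpha\notin J}\mu_\alpha k^{\varepsilon|\langle\alpha,u\rangle|}\le1 .$$

Put $m=\sum_{\alpha\in J}\lceil\mu_\alpha\rceil\alpha$. Then $m\in\Lambda$ because $J$ is full. Also $\langle m,u\rangle=0$ and $\langle m,\mathbf 1\rangle=O(k)$.

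For $x\in D$, write $t_\alpha=\langle\alpha,x-y\rangle$ and $b_\alpha=\lceil\mu_\alpha\rceil-\mu_\alpha\in[0,1)$. Since $\sum_J\mu_\alpha e^{t_\alpha}<k$, we have $\sum_J\mu_\alpha(e^{t_\alpha}-1)\le1$. By (5),
$$\langle m,x-y\rangle=\sum_J\mu_\alpha(e^{t_\alpha}-1)+\sum_J\big(b_\alpha t_\alpha-\mu_\alpha E(t_\alpha)\big)\le2 .$$
Thus $g_m(y)\le2$.

Let $x^\pm=y-k^{-1}\mathbf 1\pm\varepsilon(\log k)u$. These points lie in $D$, because $\sum_AF_\alpha(x^\pm)\le e^{-1/k}(1+1/k)<1$. They satisfy $g_m(x^\pm)=O(1)$ and $\langle\mathbf 1,x^+-x^-\rangle=2\varepsilon\log k$. Lemma 2 gives $M_p(m)\gtrsim k^{\varepsilon|1/p-1/2|}$. Apply Lemma 1. ∎

## 5. Proof of Theorem C(1)

We first use the balance condition to control the Jacobian $e^{\langle\mathbf 1,x\rangle}$. We then bound the angular average of $|K|$ by a sum of rank-one kernels and apply Schur's test.

For $\xi\in(0,\infty)^n$, let $x_\xi\in\partial D$ maximize $\langle\xi,\cdot\rangle$ on $\overline D$. For $m\in\Lambda$, the Lagrange condition gives $\lambda=\lambda_m>0$ with
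$$m=\sum_{\alpha\in A}\mu_\alpha\alpha,\qquad\mu_\alpha=\lambda F_\alpha(x_m),\qquad\lambda=\sum_\alpha\mu_\alpha\asymp\langle m,\mathbf 1\rangle .$$
Write $t_\alpha=\langle\alpha,x-x_m\rangle$ and $X(x)=(F_\alpha(x)^{1/2})_{\alpha\in A}\in\mathbb R^A$. We have $\lambda\delta(x)=\sum\mu_\alpha(1-e^{t_\alpha})$ and $E(s)\ge(e^{s/2}-1)^2$. Therefore
$$g_m(x)=\lambda\delta(x)+\sum_\alpha\mu_\alpha E(t_\alpha)\ \ge\ \lambda\big(\delta(x)+|X(x)-X(x_m)|^2\big).\tag{6}$$

### 5.1. The Jacobian estimate

**Lemma 3.** *Suppose $A$ is balanced and $0<\omega<1$. There is a constant $C$ such that*
$$\omega\,|\langle\mathbf 1,x-x_m\rangle|\le g_m(x)+C\qquad(m\in\Lambda,\ x\in D).$$

*Proof.* We must bound $\sup_{x\in D}\langle m\pm\omega\mathbf 1,x-x_m\rangle$ uniformly in $m$. This supremum is finite for each $m$. Suppose it tends to infinity along a sequence of $m$, with a fixed sign. Then $\lambda\to\infty$.

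Pass to a subsequence along which each $\mu_\alpha$ has a limit $\mu_\alpha^*\in[0,\infty]$. Since $\sum F_\alpha(x_m)=1$ and $x_m\le0$, we may also assume that one coordinate $(x_m)_i$ stays bounded. Define
$$I=\{\alpha:\mu^*_\alpha=\infty\},\quad J=\{\alpha:\mu_\alpha^*>0\},\quad U=\operatorname{span}I,\quad W=\operatorname{span}J .$$

*Step 1. If $\langle\cdot,u\rangle$ vanishes on $I$ and is nonnegative on $J$, then $J_u=J\cap u^\perp$ is a cut.*

Let $y$ be $x_m$ with its $i$-th coordinate replaced by $0$. Then $\nu_\alpha:=\lambda e^{\langle\alpha,y\rangle}\asymp\mu_\alpha$. So eventually $\nu_\alpha\ge c>0$ on $J$. Also $\nu_\alpha$ is bounded off $I$ and tends to $0$ off $J$.

Fix $T$ so large that $\nu_\alpha e^{-T\langle\alpha,u\rangle}<c$ on $J\setminus J_u$ along the sequence. Eventually,
$$J_u=\{\alpha\in A:\nu_\alpha e^{-T\langle\alpha,u\rangle}\ge c\}=\{\alpha\in A:\langle\alpha,v\rangle\le1\},\qquad v=\frac{Tu-y}{\log(\lambda/c)}.$$
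If the exponent of a pure power of $z_l$ lies in $I$, then $u_l=0$, and so $v_l\ge0$. This is the case for $l=i$, where $v_i=0$. Otherwise $y_l\to-\infty$, and eventually $v_l>0$. This proves Step 1.

Put $m^*=\sum_{\alpha\in J\setminus I}\mu_\alpha^*\alpha$. Modulo $U$, the sequence $m$ converges to $m^*$. Since $U$ is a rational subspace, the image of $\mathbb Z^n$ in $\mathbb R^n/U$ is a lattice. Hence eventually
$$m-m^*\in U.\tag{7}$$
In particular $m\in W$, so $J$ is full. Step 1 with $u=0$ shows that $J$ is a cut. By balance, $\mathbf 1\in W$.

*Step 2. Both vectors $m^*\pm\mathbf 1$ lie in the cone $\Gamma=U+\sum_{\alpha\in J}\mathbb R_{\ge0}\,\alpha$.*

The cone $\Gamma$ is polyhedral and spans $W$. It suffices to check each facet inequality $\langle\cdot,u\rangle\ge0$. For such $u$, Step 1 shows that $J_u$ is a cut, and $J_u$ spans the hyperplane $W\cap u^\perp$ of $W$.

If $J_u$ is full, balance gives $\langle\mathbf 1,u\rangle=0$. Then $\langle m^*\pm\mathbf 1,u\rangle=\langle m^*,u\rangle\ge0$.

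Otherwise $J_u$ lies in a coordinate hyperplane $\{\xi_l=0\}$. Since $J$ is full, the functional $\xi_l$ is then a positive multiple of $\langle\xi,u\rangle$ on $W$. It vanishes on $U$, so (7) gives $m_l^*\pm1=m_l\pm1\ge0$. This proves Step 2.

By Step 2, $\pm\mathbf 1=\sum_Jb_\alpha\alpha$ with fixed coefficients that satisfy $b_\alpha\ge-\mu_\alpha^*$ on $J\setminus I$. Since $\omega<1$, eventually $\omega b_\alpha>-\mu_\alpha$ for all $\alpha\in J$. By (6) and (5),
$$\langle m\pm\omega\mathbf 1,x-x_m\rangle\le\sum_J\big(\omega b_\alpha t_\alpha-\mu_\alpha E(t_\alpha)\big)\le\sum_Jb_\alpha^2/\mu_\alpha=O(1).$$
This is a contradiction. ∎

### 5.2. A partition of the frequencies

For $\xi\in(0,\infty)^n$ define a norm on $\mathbb R^n$ by
$$\|\eta\|_\xi=\max\{|\langle\eta,x-x_\xi\rangle|:\ x\in\overline D,\ g_\xi(x)\le1\}.$$
By convexity of $D$,
$$|\langle\eta,x-x_\xi\rangle|\le\|\eta\|_\xi\,(1+g_\xi(x))\qquad(x\in\overline D).\tag{8}$$
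By John's ellipsoid theorem, choose a Euclidean norm $|\cdot|_\xi$ with $\|\cdot\|_\xi\le|\cdot|_\xi\le\sqrt n\,\|\cdot\|_\xi$.

**Lemma 4.** *If $|\xi'-\xi|_\xi\le\frac14$, then $\xi'\in(0,\infty)^n$, and the norms $|\cdot|_\xi$ and $|\cdot|_{\xi'}$ agree within a factor $L=5\sqrt n$.*

*Proof.* Apply (8) with $\eta=\xi'-\xi$ along the rays from $x_\xi$ in the negative coordinate directions. This gives $|\xi_l'-\xi_l|\le\xi_l/4$, so $\xi'$ is positive.

Put $G(x)=\langle\xi',x_\xi-x\rangle$. By (8), $|G-g_\xi|\le(1+g_\xi)/4$ on $\overline D$. Thus $-\frac14\le\min_{\overline D} G\le0$. Since $g_{\xi'}=G-\min_{\overline D} G$,
$$\tfrac34(1+g_\xi)\le1+g_{\xi'}\le\tfrac32(1+g_\xi).$$
Write $x-x_{\xi'}=(x-x_\xi)-(x_{\xi'}-x_\xi)$ and apply (8) to both terms. This gives $\|\cdot\|_{\xi'}\le4\|\cdot\|_\xi$. The same argument with the roles reversed gives $\|\cdot\|_\xi\le\frac92\|\cdot\|_{\xi'}$. ∎

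Fix $0<r\le\frac14$, to be chosen later. Constants may now depend on $r$. Let $B(m,s)=\{\xi:|\xi-m|_m<s\}$ and $r_0=r/(2+2L^2)$. Choose a maximal set $\mathcal S\subset\Lambda$ for which the balls $B(m,r_0)$, $m\in\mathcal S$, are pairwise disjoint.

Suppose $B(m,s)$ meets $B(m',s)$ and $s\le\frac14$. By Lemma 4, the two norms agree within a factor $L^2$, and $|m-m'|_m<(1+L^2)s$. It follows from maximality that the balls $B(m,r/2)$, $m\in\mathcal S$, cover $\Lambda$. It follows by comparing volumes that each $B(m,r)$ meets a bounded number of the balls $B(m',r)$, $m'\in\mathcal S$.

Take rescaled bump functions $\phi_m\in C_c^\infty(B(m,r))$ with values in $[0,1]$, equal to $1$ on $B(m,r/2)$. Enumerate $\mathcal S$ and set
$$\psi_m=\phi_m\prod_{m'\text{ before }m}(1-\phi_{m'}).$$
Then $\sum_{m\in\mathcal S}\psi_m=1$ on $\Lambda$, and each $\psi_m$ vanishes on $\mathbb Z^n\setminus\Lambda$. In orthonormal coordinates for $|\cdot|_m$, the derivatives of $\psi_m$ of each order are bounded uniformly in $m$.

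### 5.3. The kernel estimate

Put $V_m=\int_De^{-g_m}dx$. Contracting $D$ toward $x_m$ shows that
$$s\longmapsto s^n\int_De^{-sg_m}dx\quad\text{is nondecreasing on }(0,\infty).\tag{9}$$

**Lemma 5.** *If $z,z'\in\Omega_A$ have logarithmic coordinates $x,y\in D$, then*
$$\int_{\mathbb T^n}|K(e^{i\theta}z,z')|\,d\theta\lesssim e^{-\langle\mathbf 1,x+y\rangle/2}\sum_{m\in\mathcal S}V_m^{-1}e^{-(\frac12-r)(g_m(x)+g_m(y))}.$$

*Proof.* Let $q=(x+y)/2\in D$. We may take $z$ and $z'$ to have positive coordinates. The monomial expansion of $K$ gives
$$|K(e^{i\theta}z,z')|=\pi^{-n}e^{-\langle\mathbf 1,q\rangle}\Big|\sum_{m\in\mathcal S}\sum_{\nu\in\mathbb Z^n}a_m(\nu)e^{i\langle\nu,\theta\rangle}\Big|,\qquad a_m(\xi)=\psi_m(\xi)\frac{e^{\langle\xi,q\rangle}}{N(\xi)}.$$
For $\xi=m+\eta$ with $|\eta|_m<r$,
$$\frac{e^{\langle\xi,q\rangle}}{N(\xi)}=\frac{e^{-g_m(q)}}{V_m}\cdot\frac{e^{\langle\eta,q-x_m\rangle}}{R_m(\eta)},\qquad R_m(\eta)=\frac1{V_m}\int_De^{\langle\eta,x'-x_m\rangle-g_m(x')}dx'.$$

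Take derivatives in orthonormal coordinates for $|\cdot|_m$. By (8) and (9):

- $R_m\ge e^{-1/4}V_m^{-1}\int_De^{-5g_m/4}\ge e^{-1/4}(4/5)^n$.
- Derivatives of $R_m$ of order $j$ are at most $e^{1/4}V_m^{-1}\int_D(1+g_m)^je^{-3g_m/4}\le C_j$ in modulus.
- Derivatives of $e^{\langle\eta,q-x_m\rangle}$ of order $j$ are at most $(1+g_m(q))^je^{r(1+g_m(q))}\le C_je^{2rg_m(q)}$ in modulus.

Thus, in these coordinates, $a_m$ is supported in a ball of radius $r$ and
$$\|a_m\|_{C^{n+1}}\lesssim V_m^{-1}e^{-(1-2r)g_m(q)}.$$
Its Fourier transform satisfies the same bound in $L^1(\mathbb R^n)$. This $L^1$ norm is unchanged by invertible affine changes of the variable $\xi$. By Poisson summation, it dominates the $L^1(\mathbb T^n)$ norm of $\sum_\nu a_m(\nu)e^{i\langle\nu,\theta\rangle}$.

Sum over $m\in\mathcal S$, and use $g_m(q)=\frac12(g_m(x)+g_m(y))$. ∎

### 5.4. Counting the pieces

**Lemma 6.** *For $\kappa>0$, uniformly in $j\in\mathbb Z$ and $x\in D$,*
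$$\sum_{m\in\mathcal S,\ 2^j\le\lambda_m<2^{j+1}}e^{-\kappa g_m(x)}\lesssim e^{-\kappa2^j\delta(x)}.$$

*Proof.* Tile $\mathbb R^A$ by cubes $Q$ of side $2^{-j/2}$. The sum $\sum_Q\exp(-\kappa2^j\operatorname{dist}(X(x),Q)^2)$ is uniformly bounded. By (6), it therefore suffices to bound the cardinality of
$$Z=\{m\in\mathcal S:\ 2^j\le\lambda_m<2^{j+1},\ X(x_m)\in Q\}.$$

Fix one element of $Z$, with data $\lambda^0,\mu^0_\alpha$. For any $m\in Z$, with data $\lambda,\mu_\alpha$, put $\rho=\lambda/\lambda^0\in[\frac12,2]$. Then $|\sqrt{\mu_\alpha}-\sqrt{\rho\mu_\alpha^0}|\le\sqrt2$. Let $I=\{\alpha:\mu_\alpha^0\ge25\}$. We obtain
$$1\le\mu_\alpha\asymp\mu_\alpha^0,\quad\mu_\alpha=\rho\mu_\alpha^0+O\big(\sqrt{\mu_\alpha^0}\big)\quad(\alpha\in I);\qquad\mu_\alpha=O(1)\quad(\alpha\notin I).\tag{10}$$

Put $U=\operatorname{span}I$ and
$$Y=\Big\{s_0\sum_{\alpha\in I}\mu^0_\alpha\alpha+\sum_{\alpha\in I}s_\alpha\sqrt{\mu_\alpha^0}\,\alpha:\ |s_0|,|s_\alpha|\le1\Big\}.$$
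This symmetric convex set contains a ball of $U$ whose radius depends only on $A$. By (10), each $m\in Z$ is within bounded distance of $CY$. There are only finitely many possibilities for the rational subspace $U$. Consequently $Z$ meets a bounded number of cosets of $U$, and two elements of $Z$ in the same coset differ by a vector in $C'Y$.

We claim that $|\eta|_m=O(1)$ for $\eta\in Y$ and $m\in Z$. Take any point of $\overline D$ with $g_m\le1$. By (6), at that point $\lambda\delta\le1$ and $\mu_\alpha E(t_\alpha)\le1$ for all $\alpha$.

For $\alpha\in I$, this gives $\sqrt{\mu_\alpha}\,t_\alpha=O(1)$. For $\alpha\notin I$, it gives $\mu_\alpha e^{t_\alpha}\le(1+\sqrt{\mu_\alpha})^2=O(1)$. Hence
$$\sum_{\alpha\in I}\mu_\alpha t_\alpha=-\lambda\delta-\sum_{\alpha\notin I}\mu_\alpha(e^{t_\alpha}-1)-\sum_{\alpha\in I}\mu_\alpha E(t_\alpha)=O(1).$$
By (10), also $\sum_I\mu^0_\alpha t_\alpha=O(1)$. This proves the claim.

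For a fixed small $\varepsilon>0$, we therefore have $m+\varepsilon Y\subset B(m,r_0)$ for all $m\in Z$. These sets are pairwise disjoint. Those in one coset of $U$ lie in a translate of $(C'+\varepsilon)Y$. Comparing volumes in $U$ shows that there are at most $(1+C'/\varepsilon)^n$ of them. ∎

### 5.5. Schur's test

Assume that $A$ is balanced. Fix $1<p<\infty$ and put $\gamma=\frac1p-\frac12$. Since $|\gamma|<\frac12$, we can choose $\omega\in(0,1)$ and then $r$ so that
$$\kappa:=\tfrac12-r-|\gamma|/\omega>0 .$$

For $f\in L^p(\Omega_A)$, let $f^*(y)$ be $e^{\langle\mathbf 1,y\rangle/p}$ times the $L^p(d\theta)$ norm of $f$ on the torus over $y$. Then $\|f\|_p^p=\pi^n\int_D(f^*)^p\,dy$.

Let $P^+$ be the operator with kernel $|K|$. Minkowski's inequality, Young's inequality on the torus and Lemma 5 give
$$(P^+f)^*(x)\lesssim\int_D\sum_{m\in\mathcal S}V_m^{-1}e^{-(\frac12-r)(g_m(x)+g_m(y))}e^{\gamma\langle\mathbf 1,x-y\rangle}f^*(y)\,dy .$$
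Apply Lemma 3 at $x$ and at $y$. The kernel on the right is then at most a constant times the symmetric kernel
$$H(x,y)=\sum_{m\in\mathcal S}V_m^{-1}e^{-\kappa g_m(x)}e^{-\kappa g_m(y)}.$$

Fix $0<s<1$. The set $D$ is the disjoint union of the parallel rays $\{y^0-\tau\mathbf 1:\tau>0\}$, $y^0\in\partial D$. On such a ray, $\delta\ge1-e^{-\tau}$, so $\delta^{-s}\le1+\tau^{-s}$. Also $e^{-\kappa g_m}$ is proportional to $e^{-\kappa\langle m,\mathbf 1\rangle\tau}$ there. Integrating along the rays and using (9), we get
$$\int_De^{-\kappa g_m}\delta^{-s}\,dy\lesssim\lambda_m^s\int_De^{-\kappa g_m}\,dy\lesssim\lambda_m^sV_m .$$
By Lemma 6,
$$\int_DH(x,y)\delta(y)^{-s}dy\lesssim\sum_{m\in\mathcal S}\lambda_m^se^{-\kappa g_m(x)}\lesssim\sum_{j\in\mathbb Z}2^{js}e^{-\kappa2^j\delta(x)}\lesssim\delta(x)^{-s}.$$

Use this with $s=1/p$ and $s=1/p'$. Schur's test, with test function $\delta^{-1/(pp')}$, shows that $H$ defines a bounded operator on $L^p(D)$. Hence $P^+$ and $P$ are bounded on $L^p(\Omega_A)$. ∎
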